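# Breuil–Kisin modules for commutative group schemes of arbitrary dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the flat commutative group schemes of finite type over every truncation of a complete regular local ring with perfect residue field of characteristic $p$, for instance over $\mathcal O_K/\pi^a$. Passing to the limit gives the classification of formal group schemes over the regular ring itself. The groups have any dimension, they need not be smooth or affine, and there is no condition on $p$ or on the ramification. Such a group is equivalent to its special fibre together with a lift of its Dieudonné module to a Breuil–Kisin module, in general not finitely generated. For finite groups this recovers the classification conjectured by Breuil. As an application, we describe smooth unipotent groups by explicit matrices and we compute the character groups of all flat commutative unipotent groups.

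## 1. Introduction

Let $k$ be a perfect field of characteristic $p>0$ and let $W=W(k)$. In this article a *frame* is a triple $(A,\sigma,E)$ where:

- $A=W\oplus\mathfrak n$ is a finite free commutative $W$-algebra, with $\mathfrak n$ a nilpotent ideal;
- $\sigma:A\to A$ is a Frobenius lift extending that of $W$, and nilpotent on $\mathfrak n$;
- $E$ is an element of $p+\mathfrak n$.

Morphisms of frames are $W$-algebra maps preserving $\sigma$ and $E$. We put $R=A/EA$, an Artin local ring with residue field $k$. An *$R$-group* is a flat commutative $R$-group scheme $G$ of finite type. Its special fibre is $G_0$ and its module of invariant differentials is $\omega_G$.

Here is the main example. A complete regular local ring $(\mathcal R,\mathfrak m)$ of dimension $r$ with residue field $k$ can be written $\mathfrak S/E\mathfrak S$, where $\mathfrak S=W[[x_1,\dots,x_r]]$ and $E$ has constant term $p$. With $\sigma(x_i)=x_i^p$, the ring $A=\mathfrak S/(x_1,\dots,x_r)^a$ is a frame and $R=\mathcal R/\mathfrak m^a$.

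### 1.1. Motivation, results, plan of the article

**1.1.1. Motivation.** Romagny and Tossici [RT19] showed that Weil restriction identifies smooth affine group schemes over the dual numbers with group extensions. They deduced a Dieudonné theory for smooth commutative unipotent groups over that ring. They asked for versions covering non-smooth and non-affine groups and more general thickenings. Their stated aim was to compute character groups of smooth and of finite unipotent groups over truncated discrete valuation rings. We solve these problems for commutative groups.

Over such bases, the theory of *finite* groups is well developed. Breuil's conjectural classification over $\mathcal O_K$ was proved by Kisin [Ki06] for odd $p$, and by Kim, Lau and Liu [Kim12, La14, Li13] for $p=2$. Vasiu–Zink and Lau extended it to complete regular local rings [VZ10, La14]. Madapusi and Mondal [MM25] treat finite groups over arbitrary $p$-adic bases, and Kothari and Mundinger [KM26] give a Cartier theory for finite connected groups.

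In positive dimension, the theories of Cartier, Honda [Ho70] and Fontaine [Fo77] describe formal Lie groups, so they see only the completion of a group scheme along its unit section. Abelian schemes are covered by the Serre–Tate theorem, and some special families are known explicitly, see for instance [WW80]. We show that Breuil's classification holds in all dimensions, once finite generation of the modules is given up.

**1.1.2. Results.** An $A$-module $P$ is *relatively flat* if $\operatorname{Tor}_1^A(P,W)=0$. Its *reduction* is $P/\mathfrak nP$. A *Breuil module* over $A$ is a relatively flat $A$-module $\mathfrak M$ with linear maps
$$F:\sigma^*\mathfrak M\to\mathfrak M,\qquad V:\mathfrak M\to\sigma^*\mathfrak M,\qquad FV=E,\quad VF=E.$$
We write $\varphi(m)=F(1\otimes m)$. Breuil modules over the frame $(W,\sigma,p)$ are the usual Dieudonné modules.

To each $R$-group $G$ we attach contravariantly a Breuil module $\mathfrak M(G)$. When $A=W$ we denote it by $M(G)$. Let $\mathrm{Gr}/R$ be the category of $R$-groups. Let $\mathrm{Tr}/A$ be the category of triples $(G_0,\mathfrak M,\iota)$ formed by a $k$-group, a Breuil module over $A$, and an isomorphism $\iota:\mathfrak M/\mathfrak n\mathfrak M\simeq M(G_0)$. A morphism of triples is a pair $(f_0:G_0\to G'_0,\ f:\mathfrak M'\to\mathfrak M)$ such that $f$ lifts $M(f_0)$.

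**Theorem A** (see 2.3.3, 4.0.1 and 4.3.1).

*(1) The functor $G\mapsto(G_0,\mathfrak M(G))$ is an equivalence*
$$\mathrm{Gr}/R\xrightarrow{\ \sim\ }\mathrm{Tr}/A.$$
*It commutes with morphisms of frames.*

*(2) The functor $\mathfrak M$ is exact, and $\operatorname{coker}F\simeq\omega_G$. The group $G$ is smooth if and only if $F$ is injective modulo $\mathfrak n$.*

*(3) The same equivalence holds for flat commutative formal group schemes of finite type over $\mathcal R=\mathfrak S/E\mathfrak S$, with complete Breuil modules over $\mathfrak S$.*

For $\mathcal R=\mathcal O_K$, the modules in (3) are the $x$-adically complete, $x$-torsion-free $W[[x]]$-modules with $F$ and $V$ as above.

For unipotent groups the special fibre can be read off from the module, and only linear algebra remains. Let $A[\varphi]$ be the skew polynomial ring with $\varphi a=\sigma(a)\varphi$. We call *Honda matrix* a matrix
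$$u=E\cdot 1_d+C_1\varphi+\dots+C_h\varphi^h,\qquad C_i\in\mathrm M_d(A),$$
in which every $C_i$ is strictly lower triangular modulo $\mathfrak n$.

**Theorem B** (see 5.2.1).

*(1) The functor $\mathfrak M$ is an anti-equivalence from $R$-groups with unipotent special fibre to Breuil modules whose reduction is finitely generated over $W[\varphi]$ and killed by a power of $V$. It is also an anti-equivalence from finite $R$-groups of $p$-power order to Breuil modules whose reduction has finite length.*

*(2) Smooth $R$-groups with connected unipotent special fibre are anti-equivalent to the left $A[\varphi]$-modules of the form $A[\varphi]^d/A[\varphi]^du$, with $u$ a Honda matrix. The integer $d$ is the dimension of the group.*

*(3) For every $R$-group $G$ with unipotent special fibre,*
$$\operatorname{Hom}(G,\mathbb G_m)\simeq\{m\in\mathfrak M(G):Vm=1\otimes m\}.$$

**1.1.3. Comments.** We define $\mathfrak M(G)$ as an $\operatorname{Ext}^1$ on the prismatic site. This is the definition that Anschütz and Le Bras [ALB23] use for $p$-divisible groups, following Berthelot, Breen and Messing [BBM82]. The first task is to show that it behaves well for arbitrary groups. Already $\mathfrak M(\mathbb G_a)=\bigoplus_{i\ge0}A/\sigma^i(E)$ is neither finite nor flat over $A$.

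The second task is to compare deformations of groups with deformations of modules. As in [VZ10] and [La14], we use induction along thickenings whose kernel is killed by $\sigma$. The truncated prisms involved also appear in [It23]. Schlessinger's fibre product argument [Sc68] reduces each step to the dual numbers. There we describe all deformations by a commutative version of the Weil extension of [RT19], and we compute their modules. The proof does not use the known classifications of finite or $p$-divisible groups over $R$.

Our matrices are named after Honda's special elements [Ho70], which have $p$ in place of $E$.

**1.1.4. Further developments.** We do not treat arbitrary Artin rings, where an analogue of Zink's Dieudonné displays should replace Breuil modules. We also do not decide which of the formal group schemes in Theorem A(3) are algebraizable. Commutativity is used throughout.

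**1.1.5. Plan of the article.** Subsections 1.2 and 1.3 collect preliminaries. Section 2 constructs the functor $\mathfrak M$. Section 3 studies deformations of modules and settles the case of the dual numbers. Theorem A is completed in Section 4, and Theorem B is proved in Section 5. The Appendix contains two vanishing statements for Ext groups.

### 1.2. Frames and Breuil modules

**1.2.1. Small extensions.** A surjection of frames $A'\to A$ is a *small extension* if its kernel is $W\nu$ for some $\nu\ne0$ with $\mathfrak n'\nu=0$ and $\sigma(\nu)=0$. Since $E$ is a nonzerodivisor, the kernel of $R'\to R$ is then isomorphic to $k$. The basic example is $W[\varepsilon]\to W$, with $\varepsilon^2=\sigma(\varepsilon)=0$ and $E=p$.

Every frame is obtained from $W$ by finitely many small extensions. Indeed, the last nonzero power of $\mathfrak n$ contains a nonzero element killed by $\sigma$. Dividing it by the largest possible power of $p$ gives a suitable $\nu$.

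A *lattice* is a finite $A$-module which is free over $W$. Intersecting a lattice $N$ with the subspaces $\mathfrak n^iN[1/p]$ shows that it is an iterated extension of copies of $W$.

**1.2.2. Lemma.** *Let $f:P\to Q$ be a map of relatively flat $A$-modules, with reduction $\bar f$.*

*(1) We have $\operatorname{Tor}^A_i(P,N)=0$ for all lattices $N$ and all $i>0$. Base change along a $W$-linear or $\sigma$-semilinear ring map between frames preserves relatively flat modules and their short exact sequences.*

*(2) If $\bar f$ is injective, then $f$ is injective with relatively flat cokernel.*

*(3) If $\bar f$ is surjective, then $f$ is surjective, and $\ker f$ is relatively flat with reduction $\ker\bar f$.*

*Proof.* The vanishing in (1) holds for $i=1$ by dévissage. It follows for all $i$ because syzygies of lattices are lattices. The target of a ring map as in (1) is a lattice, which gives the second assertion. A filtration of $A$ by copies of $W$ induces a finite filtration of $f$ whose graded pieces are all $\bar f$. Together with the long exact sequence of Tor, this gives (2) and (3). ∎

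**1.2.3. Smooth Breuil modules.** A Breuil module is *smooth* if on its reduction $F$ is injective with finite-dimensional cokernel. By the lemma, $F$ itself is then injective with relatively flat cokernel. This cokernel is free over $R$: the module $R$ is relatively flat, so a map $R^d\to\operatorname{coker}F$ which is bijective modulo $\mathfrak n$ is bijective. A linear map between smooth Breuil modules which commutes with $F$ also commutes with $V$.

### 1.3. Prismatic generalities

A frame defines a bounded prism $(A,(E))$. We use the site of bounded prisms $B$ over it, with the flat topology and the sheaves $\mathcal O(B)=B$ and $\overline{\mathcal O}(B)=B/EB$. An $R$-scheme $X$ defines a sheaf $\underline X(B)=X(B/EB)$. In particular $\underline{\mathbb G}_a=\overline{\mathcal O}$.

**1.3.1. Results used.** Let $X$ be smooth, separated and of finite type over $R$. We need the following results of Bhatt and Scholze [BS22, Theorem 1.8, Theorem 15.3, Proposition 7.11].

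- **(P1)** The complex $\Delta(X)=R\Gamma(\underline X,\mathcal O)$ is bounded and derived $p$-complete. It commutes with completed base change of prisms. For $A=W$, its Frobenius twist is crystalline cohomology.
- **(P2)** For affine $X$ there are natural isomorphisms $H^j(\underline X,\overline{\mathcal O})\simeq\Omega^j_{X/R}$, the twists being trivialized by $E$. In degree one, $df$ corresponds to the Bockstein of $f$.
- **(P3)** For affine $X$, Frobenius factors naturally as $L\sigma^*\Delta(X)\simeq L\eta_E\Delta(X)\to\Delta(X)$.
- **(P4)** A syntomic cover of $B/EB$ is refined by the reduction of a flat cover of the prism $B$.

No completion is needed in (P1) for a morphism of frames, or in (P3), because the ring maps are finite and the rings are noetherian. By (P4), the functor $G\mapsto\underline G$ is exact on $R$-groups.

We also use the Breen–Deligne resolution [BBM82, 2.1], [Sch19, Theorem 4.5]. Every abelian sheaf $G$ has a functorial resolution $Q_\bullet(G)$ whose terms are finite sums of sheaves $\mathbb Z[G^n]$. It ends with the usual map $\mathbb Z[G^2]\to\mathbb Z[G]$.

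Reduction modulo $E$ and (P2) give a natural map
$$\theta:H^1(\underline X,\mathcal O)\to H^0(X,\Omega^1_{X/R}).$$

**1.3.2. Lemma.** *We have $\theta\circ\varphi=0$. If $A=W$, the following sequence is exact:*
$$0\to\sigma^*H^1(\underline X,\mathcal O)\xrightarrow{F}H^1(\underline X,\mathcal O)\xrightarrow{\theta}H^0(X,\Omega^1_{X/k}).$$

*Proof.* Represent the sheafification of $\Delta$ on $X$ by a complex $C$ of $E$-torsion-free sheaves in degrees $\ge0$. Recall that $(\eta_EC)^i=\{c\in E^iC^i:dc\in E^{i+1}C^{i+1}\}$. The definition gives $\mathcal H^0(C/\eta_EC)=0$. It also gives a natural map $\mathcal H^1(C/\eta_EC)\to\mathcal H^1(C/EC)$.

This map is injective. Indeed, if $c=dz+Ey$ and $dc\in E^2C^2$, then $Ey\in(\eta_EC)^1$. Both claims now follow from (P3) and the long exact cohomology sequence. ∎

## 2. The Breuil module of a group scheme

For an $R$-group $G$ we put
$$\mathfrak M(G)=\operatorname{Ext}^1(\underline G,\mathcal O),$$
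with $F$ induced by the Frobenius of $\mathcal O$. The sequence $0\to\mathcal O\xrightarrow{E}\mathcal O\to\overline{\mathcal O}\to0$ defines a class $\kappa\in\mathfrak M(\mathbb G_a)$. Its pullback under multiplication by $a\in A$ is $a\kappa$.

A cohomology class on $G$ is *primitive* if its pullback under addition is the sum of its pullbacks under the two projections. Classes coming from extensions are primitive, and the primitive $1$-forms are the invariant ones. For smooth $G$ we therefore obtain
$$\theta:\mathfrak M(G)\to\omega_G.$$
We choose signs so that $\theta(\kappa)=dt$.

### 2.1. Smooth connected groups over $k$

**2.1.1. Proposition.** *Let $G$ be a smooth connected $k$-group and $M=M(G)$.*

*(1) We have $\operatorname{Hom}(\underline G,\mathcal O)=\operatorname{Ext}^2(\underline G,\mathcal O)=0$.*

*(2) The map $f\mapsto f^*\kappa$ is an isomorphism $\operatorname{Hom}(G,\mathbb G_a)\simeq M[p]$.*

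*(3) We have $M/pM=\operatorname{Ext}^1(\underline G,\overline{\mathcal O})$. Sending an extension of groups to the associated extension of sheaves gives an exact sequence*
$$0\to\operatorname{Ext}^1(G,\mathbb G_a)\to M/pM\xrightarrow{\theta}\omega_G\to0.$$

*(4) The sequence $0\to\sigma^*M\xrightarrow{F}M\xrightarrow{\theta}\omega_G\to0$ is exact.*

*Proof.* By (P1) we have $H^0(\underline G^n,\mathcal O)=W$ for all $n$. In the spectral sequence of the Breen–Deligne resolution, the row of $H^0$'s is thus the same as for the zero group, so it is acyclic. Hence $\operatorname{Hom}(\underline G,\mathcal O)=0$, and $M$ is the group of primitive elements of $H^1(\underline G,\mathcal O)$.

On the étale site of smooth $k$-schemes, consider the complex of sheaves $\overline\Delta:X\mapsto R\Gamma(\underline X,\overline{\mathcal O})$. Its cohomology sheaves are the $\Omega^j$, by (P2). The Breen–Deligne resolution identifies $R\operatorname{Hom}(G,\overline\Delta)$ with $R\operatorname{Hom}(\underline G,\overline{\mathcal O})$. It also identifies $\operatorname{Ext}^i(G,\Omega^0)$ with the fppf group $\operatorname{Ext}^i(G,\mathbb G_a)$. We obtain a spectral sequence
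$$\operatorname{Ext}^i(G,\Omega^j)\Longrightarrow\operatorname{Ext}^{i+j}(\underline G,\overline{\mathcal O}).$$
Its three terms of total degree $2$ vanish by A.1 and A.2. So $\operatorname{Ext}^2(\underline G,\overline{\mathcal O})=0$, and $p$ is surjective on $\operatorname{Ext}^2(\underline G,\mathcal O)$. This module is derived $p$-complete, hence zero. This proves (1).

Statements (2) and (3) follow from (1), the long exact sequence of multiplication by $p$, and the terms of total degree at most $1$.

In (4), the map $\theta$ is surjective by (3). Lemma 1.3.2 shows that $F$ is injective and that $\theta F=0$. Let $m\in M$ satisfy $\theta(m)=0$. The same lemma gives $m=Fm'$ with $m'\in\sigma^*H^1(\underline G,\mathcal O)$. Since $F$ is also injective for $G\times G$, the class $m'$ is primitive. ∎

**2.1.2. Example: the additive group.** The Frobenius of $\mathcal O$ commutes with $p$ and induces $t\mapsto t^p$ on $\overline{\mathcal O}$. Hence $\varphi\kappa$ is the pullback of $\kappa$ under $t\mapsto t^p$. Since $p$ kills $\mathbb G_a$, statement (2) shows that $M(\mathbb G_a)$ has $k$-basis $\kappa,\varphi\kappa,\varphi^2\kappa,\dots$

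**2.1.3. Example: the multiplicative group.** The module $M(\mathbb G_m)$ is derived $p$-complete, so by (2) and (3) it is free of rank one. The crystalline class of $dt/t$ gives a nonzero element with $\varphi m=pm$. After dividing by a power of $p$ we obtain a generator with this property.

### 2.2. Smooth connected groups over $R$

**2.2.1. Proposition.** *Let $G$ be a smooth connected $R$-group. Then $\operatorname{Hom}(\underline G,\mathcal O)$ and $\operatorname{Ext}^2(\underline G,\mathcal O)$ vanish. The module $\mathfrak M(G)$ is relatively flat and commutes with morphisms of frames. The sequence*
$$0\to\sigma^*\mathfrak M(G)\xrightarrow{F}\mathfrak M(G)\xrightarrow{\theta}\omega_G\to0$$
*is exact. Thus $\mathfrak M(G)$, with $V=F^{-1}E$, is a smooth Breuil module.*

*Proof.* Let $K=R\operatorname{Hom}(Q_{\le4}(\underline G),\mathcal O)$, where we keep the terms of degree at most $4$ in the resolution. Then $H^i(K)=\operatorname{Ext}^i(\underline G,\mathcal O)$ for $i\le3$. The complex $K$ is built from finitely many complexes $\Delta(G^n)$, so it commutes with derived base change of frames.

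By 2.1.1(1), the complex $K\otimes^L_AW$ has no cohomology in degrees $0$ and $2$. By dévissage the same holds for $K\otimes_A^LN$, for every lattice $N$. The case $N=A$ is the asserted vanishing.

It follows that $N\mapsto H^1(K\otimes^L_AN)$ is exact on lattices. A finite free presentation of $N$ then shows that the natural map
$$\mathfrak M(G)\otimes_AN\to H^1(K\otimes_A^LN)$$
is bijective. So $\mathfrak M(G)\otimes_A-$ is exact on lattices, which gives relative flatness. Taking for $N$ the target of a morphism of frames gives base change.

Finally, the displayed sequence is a complex by 1.3.2, and its reduction is exact by 2.1.1(4). It is exact by 1.2.2. ∎

### 2.3. Arbitrary groups

Quotients by flat closed subgroups exist over Artin local rings [SGA3, VI$_A$, 3.2]. A *resolution* of an $R$-group $G$ is an exact sequence $0\to G\to H\to Q\to0$ with $H$ and $Q$ smooth and connected.

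**2.3.1. Obstructions.** We recall Illusie's results [Il72, VII, 4.2]. Let $R'\to R$ be a surjection of Artin local rings with kernel isomorphic to $k$. Let $H$ be a smooth $R$-group, and let $\mathfrak h$ be $\operatorname{Lie}H_0$ viewed as a vector group.

1. The obstruction to lifting $H$ to an $R'$-group lies in $\operatorname{Ext}^2(H_0,\mathfrak h)$. If it vanishes, the isomorphism classes of lifts form a torsor under $\operatorname{Ext}^1(H_0,\mathfrak h)$.
2. Let $H'$ be a lift, $G'$ an $R'$-group, and $f:G'_R\to H$ a homomorphism. The obstruction to lifting $f$ lies in $\operatorname{Ext}^1(G'_0,\mathfrak h)$. Changing $H'$ by a class $\xi$ changes it by $\pm f_0^*\xi$.

By A.1, smooth connected groups always lift.

**2.3.2. Lemma.** *Every $R$-group $G$ has a resolution.*

*Proof.* First we embed $G_0$. Let $S$ be its reduced identity component. There is a finite subgroup $N$ with $G_0=S+N$ [Bri15, Theorem 1.1]. It embeds in the unit group $U$ of its group algebra, which is smooth and connected. The pushout $H_0=(G_0\times U)/N$ contains $G_0$. It is a quotient of $S\times U$, so it is smooth and connected.

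By A.1 applied to $H_0/G_0$, the map $\operatorname{Ext}^1(H_0,\mathfrak h)\to\operatorname{Ext}^1(G_0,\mathfrak h)$ is surjective. At each small extension, 2.3.1 therefore allows us to choose the lift of $H_0$ so that the embedding lifts as well. We obtain a homomorphism $G\to H$. It is a closed immersion because it is one on special fibres. Put $Q=H/G$. ∎

**2.3.3. Proposition.** *The functor $\mathfrak M$ is an exact functor from $R$-groups to Breuil modules, and it commutes with morphisms of frames. We have $\operatorname{coker}F\simeq\omega_G$. The group $G$ is smooth if and only if $F$ is injective on $M(G_0)$.*

*Proof.* Over $k$, a homomorphism $\underline G_0\to\mathcal O$ vanishes on the reduced identity component, by 2.1.1(1). So it factors through a finite group. Since $\mathcal O$ is torsion-free, it is zero.

Choose a resolution of $G$. By the preceding remark, $M(Q_0)\to M(H_0)$ is injective. By 2.2.1 and 1.2.2 we obtain an exact sequence of relatively flat modules
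$$0\to\mathfrak M(Q)\to\mathfrak M(H)\to\mathfrak M(G)\to0,$$
and $\operatorname{Hom}(\underline G,\mathcal O)=0$. This proves base change and defines $V$ on $\mathfrak M(G)$.

Let $G\to H'$ be any homomorphism to a smooth connected group. The embedding $G\subset H\times H'$ defines the same $V$ as $G\subset H$, because $\mathfrak M(H)\to\mathfrak M(G)$ is surjective. Hence $\mathfrak M(H')\to\mathfrak M(G)$ commutes with $V$. So $V$ is independent of the resolution and functorial.

The vanishing of $\operatorname{Hom}(-,\mathcal O)$ makes $\mathfrak M$ left exact. If $G'\subset G$ is a flat closed subgroup, then $\mathfrak M(H)\to\mathfrak M(G')$ is surjective, so $\mathfrak M$ is exact.

The snake lemma identifies the kernel and cokernel of $F$ with those of $\omega_Q\to\omega_H$. The cokernel is $\omega_G$. Over $k$, the kernel vanishes exactly when $H_0\to Q_0$ is smooth. ∎

## 3. Deformations along a small extension

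Let $A'\to A$ be a small extension with kernel $W\nu$. We write $\operatorname{Lift}(G,A')$ for the groupoid of lifts of an $R$-group $G$ to $R'$. Similarly, $\operatorname{Lift}(\mathfrak M,A')$ is the groupoid of lifts of a Breuil module $\mathfrak M$.

### 3.1. Lifts of Breuil modules

Since $\sigma(\nu)=0$, the Frobenius of $A'$ factors through a map $s:A\to A'$. For every lift $\mathfrak M'$ of $\mathfrak M$ we thus have $\sigma^*\mathfrak M'=s^*\mathfrak M$, canonically.

Let $\mathfrak M$ be a smooth Breuil module with reduction $M$. Choose $e_1,\dots,e_d\in\mathfrak M$ lifting a basis of $\operatorname{coker}F$, and put $v_i=Ve_i$. The families $v'=(v'_i)$ of lifts of the $v_i$ to $s^*\mathfrak M$ form a torsor under $(\nu\,\sigma^*M)^d$. For such a family, put
$$\mathfrak M_{v'}=\Big(s^*\mathfrak M\oplus\bigoplus_iA'e'_i\Big)\Big/\big(Ee'_i-v'_i\big)_i .$$
This is an extension of $R'^d$ by $s^*\mathfrak M$, so it is relatively flat. Its base change to $A$ is $\mathfrak M$. Let $F$ be the inclusion of $s^*\mathfrak M$. Let $V$ be multiplication by $E$ on $s^*\mathfrak M$, and $Ve'_i=v'_i$. Then $\mathfrak M_{v'}$ is a lift of the Breuil module $\mathfrak M$.

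**3.1.1. Lemma.** *Every lift of $\mathfrak M$ is isomorphic to some $\mathfrak M_{v'}$. The isomorphisms of lifts $\mathfrak M_{v'}\to\mathfrak M_{v''}$ are given by $e'_i\mapsto e''_i+\nu m_i$, where $m_i\in M$ and $v'_i-v''_i=\nu\,Vm_i$.*

*Proof.* In a lift $\mathfrak M'$, choose lifts $e'_i$ of the $e_i$ and put $v'_i=Ve'_i$. The resulting map $\mathfrak M_{v'}\to\mathfrak M'$ is an isomorphism by 1.2.2.

A morphism of lifts commutes with $F$ exactly when it is the identity on $s^*\mathfrak M$. It is then determined by the images of the $e'_i$, which have the stated form. The condition on the $m_i$ says that the relations are preserved. ∎

**3.1.2. Lemma.** *Let $\mathfrak P'$ be a Breuil module over $A'$, with base change $\mathfrak P$ to $A$. Let $f:\mathfrak M\to\mathfrak P$ be a surjection, with $\mathfrak M$ smooth. Then $f$ lifts to a surjection $\mathfrak M'\to\mathfrak P'$, for some lift $\mathfrak M'$ of $\mathfrak M$.*

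*Proof.* Choose $y_i\in\mathfrak P'$ lifting $f(e_i)$. For any lifts $v'_i$, the differences $(s^*f)(v'_i)-Vy_i$ lie in $\nu\,s^*\mathfrak P$. Since $f$ is surjective, we can modify the $v'_i$ so that these differences vanish. Define $\mathfrak M_{v'}\to\mathfrak P'$ by $F\circ s^*f$ on $s^*\mathfrak M$ and by $e'_i\mapsto y_i$. This respects the relations and commutes with $F$ and $V$. It is surjective by 1.2.2. ∎

### 3.2. The exponential

Until the end of Section 3 the small extension is $W[\varepsilon]\to W$. Base change from $k$ to $k[\varepsilon]$ is denoted by a subscript $\varepsilon$. Thus $\mathfrak M(H_\varepsilon)=M(H)[\varepsilon]$.

Let $H'$ be a smooth $k[\varepsilon]$-group, and let $\mathfrak h$ be the Lie algebra of its special fibre, viewed as a vector group. The *exponential* $\exp:\mathfrak h_\varepsilon\to H'$ sends $X$ to the infinitesimal point $\varepsilon X$; compare [RT19, Appendix A]. It is functorial in $H'$. We regard invariant forms on the special fibre as linear maps $\mathfrak h\to\mathbb G_a$.

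**3.2.1. Lemma.** *Let $H$ be a smooth connected $k$-group and $m\in M(H)$. For $\exp:\mathfrak h_\varepsilon\to H_\varepsilon$ we have*
$$\exp^*m=\varepsilon\cdot\theta(m)^*\kappa .$$

*Proof.* By additivity it suffices to restrict to lines. For $X\in\mathfrak h(k)$, let $g_X:\mathbb G_{a,\varepsilon}\to H_\varepsilon$ be the map $t\mapsto\exp(tX)$. It vanishes modulo $\varepsilon$. By 2.1.2 we can write
$$g_X^*m=\varepsilon\sum_i c_i(X)\varphi^i\kappa,\qquad c_i(X)\in k.$$
These coefficients are compatible with extension of the perfect field $k$, so we may assume that $k$ is infinite.

Let $a\in k$. The map $g_{aX}$ is the composite of $g_X$ with multiplication by $a$. This gives $c_i(aX)=a^{p^i}c_i(X)$. It is also the base change of $g_X$ along the morphism of frames $\varepsilon\mapsto[a]\varepsilon$. This gives $c_i(aX)=a\,c_i(X)$. Hence $c_i=0$ for $i>0$.

Applying $\theta$, we find $\varepsilon c_0(X)\,dt=g_X^*\theta(m)=\varepsilon\langle X,\theta(m)\rangle dt$. ∎

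### 3.3. The dual numbers

**3.3.1. Proposition.** *Let $G$ be a smooth connected $k$-group and $M=M(G)$. The functor*
$$\mathfrak M:\operatorname{Lift}(G,W[\varepsilon])\to\operatorname{Lift}(M,W[\varepsilon])$$
*is bijective on isomorphism classes, and on automorphisms of the trivial lift.*

*Proof.* Let $\mathfrak g=\operatorname{Lie}G$. Choose $e_1,\dots,e_d\in M$ as in 3.1. The forms $\alpha_i=\theta(e_i)$ are coordinates on $\mathfrak g$. By 3.1.1, the trivial lift of $M$ has automorphism group $(\ker V)^d$. The set of isomorphism classes of lifts is $(\operatorname{coker}V)^d$. Proposition 2.1.1 gives
$$\ker V=M[p]\simeq\operatorname{Hom}(G,\mathbb G_a),$$
$$F:\operatorname{coker}V\xrightarrow{\ \sim\ }\ker(M/pM\to\omega_G)=\operatorname{Ext}^1(G,\mathbb G_a).\tag{$*$}$$

*Automorphisms.* The automorphisms of the trivial lift $G_\varepsilon$ are the maps $1+\exp\circ f$ with $f\in\operatorname{Hom}(G,\mathfrak g)$. By 3.2.1, such a map sends $e_i$ to $e_i+\varepsilon(\alpha_i\circ f)^*\kappa$. This is the required bijection.

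*Description of the lifts of $G$.* Let $\xi\in\operatorname{Ext}^1(G,\mathfrak g)$ be the class of
$$0\to\mathfrak g\xrightarrow{\ j\ }T\to G\to0.$$
Choose a linear section $\lambda$ of $\operatorname{Lie}T\to\mathfrak g$, and put
$$G_\xi=\operatorname{coker}\big(j-\exp\circ\lambda:\mathfrak g_\varepsilon\to T_\varepsilon\big).$$
This is a lift of $G$.

Every lift $G'$ arises in this way. Indeed, its Weil restriction $T$ to $k$ is an extension of $G$ by $\mathfrak g$. The counit $\beta:T_\varepsilon\to G'$ satisfies $\beta\circ j=\exp$ by definition. It satisfies $\beta\circ\exp\circ\lambda=\exp$ by functoriality, for any $\lambda$. So it induces a map $G_\xi\to G'$ lifting the identity, which is an isomorphism by flatness.

It now suffices to show that the class of $\mathfrak M(G_\xi)$ corresponds under $(*)$ to $(\alpha_{i*}\xi)_i$.

*The module of $G_\xi$.* By exactness, $\mathfrak M(G_\xi)$ is the kernel of
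$$j^*-\lambda^*\exp^*:M(T)[\varepsilon]\to M(\mathfrak g)[\varepsilon].$$
View $M$ as a submodule of $M(T)$, and choose $z_i\in M(T)$ with $j^*z_i=\alpha_i^*\kappa$. By 3.2.1, the elements $e'_i=e_i+\varepsilon z_i$ lie in the kernel. We have $Ve'_i=v_i+\varepsilon Vz_i$. Here $Vz_i\in\sigma^*M$, since $V=0$ on $M(\mathfrak g)$. So the class of $\mathfrak M(G_\xi)$ is $(Vz_i)_i$. Its image under $(*)$ is the class of $(pz_i)_i$ in $(M/pM)^d$.

Represent $z_i$ by an extension $0\to\mathcal O\to\mathcal Z\to\underline T\to0$. Let $\mathcal Y\subset\mathcal Z$ be the preimage of $\underline{\mathfrak g}$. The equality $j^*z_i=\alpha_i^*\kappa$ provides a map $\mathcal Y\to\mathcal O$ which is multiplication by $p$ on $\mathcal O$ and lifts $\alpha_i:\underline{\mathfrak g}\to\overline{\mathcal O}$. Push out
$$0\to\mathcal Y\to\mathcal Z\to\underline G\to0$$
along this map. We obtain an element of $M$. Its pullback to $T$ is $pz_i$, and its image in $\operatorname{Ext}^1(\underline G,\overline{\mathcal O})$ is $\alpha_{i*}\xi$. This proves the claim. ∎

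## 4. The equivalence of categories

Part (2) of Theorem A is Proposition 2.3.3. We restate part (1). It is proved in 4.1 for smooth connected groups and in 4.2 in general. Part (3) is proved in 4.3.

**4.0.1. Theorem.** *For every frame, the functor*
$$\Phi:\mathrm{Gr}/R\to\mathrm{Tr}/A,\qquad G\mapsto(G_0,\mathfrak M(G)),$$
*is an equivalence.*

### 4.1. Proof of the main theorem: smooth connected groups

**4.1.1. Proposition.** *Let $A'\to A$ be a small extension and $G$ a smooth connected $R$-group. Then*
$$\mathfrak M:\operatorname{Lift}(G,A')\to\operatorname{Lift}(\mathfrak M(G),A')$$
*is an anti-equivalence.*

*Proof.* Consider first a morphism of small extensions $(A'_1\to A_1)\to(A'_2\to A_2)$ which is bijective on kernels. Base change along it is an equivalence on groupoids of lifts. For smooth Breuil modules this follows from 3.1.1. For groups it follows from $R'_1=R_1\times_{R_2}R'_2$ and gluing of flat schemes [SP, Tag 07RX].

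Now let $A''=A'\times_AA'$. This is a frame, and we have two such morphisms:
$$(A'\to A)\ \xleftarrow{\ \mathrm{pr}_2\ }\ (A''\xrightarrow{\mathrm{pr}_1}A')\ \xrightarrow{\ \rho\ }\ (W[\varepsilon]\to W).$$
Here $\rho(a,a+w\nu)=\bar a+w\varepsilon$, where $\bar a$ is the image of $a$ in $W$. The map $\rho$ commutes with $\sigma$ because $\sigma(\nu)=0$.

By 2.3.1 there is a lift $G'$ of $G$. Any such lift gives equivalences
$$\operatorname{Lift}(G,A')\xleftarrow{\ \sim\ }\operatorname{Lift}(G',A'')\xrightarrow{\ \sim\ }\operatorname{Lift}(G_0,W[\varepsilon]).$$
The base change of $G'$ along the diagonal $A'\to A''$ maps to $G'$ on the left and to the trivial lift on the right. There are corresponding equivalences for modules, and $\mathfrak M$ commutes with them by 2.3.3.

Proposition 3.3.1 now shows that our functor is bijective on isomorphism classes and on automorphisms of $G'$. Since $G'$ was arbitrary, it is an anti-equivalence. ∎

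**4.1.2. Corollary.** *The functor $\Phi$ is an equivalence between the full subcategories where $G_0$ is smooth and connected.*

*Proof.* By induction along small extensions, the lifts of $G_0$ to $R$ are anti-equivalent to the lifts of $M(G_0)$ to $A$. So $\Phi$ is essentially surjective. It is also bijective on isomorphisms, because an isomorphism of special fibres lets us regard two groups as lifts of the same $k$-group.

A morphism $f$ from one object to another is the same as an automorphism $\left(\begin{smallmatrix}1&0\\f&1\end{smallmatrix}\right)$ of their product. Since $\Phi$ is additive, it is therefore fully faithful. ∎

### 4.2. Proof of the main theorem: the general case

**4.2.1. Lemma.** *Let $H$ be a smooth connected $R$-group. For a flat closed subgroup $G\subset H$, put $\mathfrak K(G)=\ker(\mathfrak M(H)\to\mathfrak M(G))$.*

*(1) Let $G_0\subset H_0$ be a closed subgroup. Let $\mathfrak M(H)\to\mathfrak P$ be a morphism of Breuil modules lifting $M(H_0)\to M(G_0)$. Its kernel is $\mathfrak K(G)$ for a unique flat closed subgroup $G\subset H$ lifting $G_0$.*

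*(2) If $G_0\subset G'_0$ and $\mathfrak K(G')\subset\mathfrak K(G)$, then $G\subset G'$.*

*Proof.* We have $\mathfrak K(G)=\mathfrak M(H/G)$. In (2), Corollary 4.1.2 gives a homomorphism $H/G\to H/G'$ compatible with the projections from $H$. This proves (2), and also the uniqueness in (1).

By 1.2.2, the kernel in (1) is a Breuil module lifting $M(H_0/G_0)$. By 4.1.2, its inclusion into $\mathfrak M(H)$ comes from a homomorphism $H\to Q$ lifting $H_0\to H_0/G_0$. This homomorphism is faithfully flat by the fibre criterion. Take $G$ to be its kernel. ∎

**4.2.2. Essential surjectivity.** Let $(G_0,\mathfrak P,\iota)$ be a triple. Embed $G_0$ in a smooth connected group $H_0$. Applying 3.1.2 repeatedly, lift $M(H_0)\to M(G_0)$ to a surjection $\mathfrak M\to\mathfrak P$. By 4.1.2 we have $\mathfrak M=\mathfrak M(H)$ for a lift $H$ of $H_0$. Lemma 4.2.1 gives a lift $G\subset H$ of $G_0$ with $\mathfrak M(G)=\mathfrak P$.

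**4.2.3. Full faithfulness.** Let $(f_0,f):\Phi(G)\to\Phi(G')$ be a morphism. Choose embeddings $G\subset H$ and $G'\subset H'$ in smooth connected groups. Let $\mathfrak K$ be the kernel of
$$\mathfrak M(H\times H')\to\mathfrak M(G)\oplus\mathfrak M(G')\xrightarrow{(1,f)}\mathfrak M(G).$$
A homomorphism $g:G\to G'$ lifting $f_0$ satisfies $\mathfrak M(g)=f$ if and only if its graph $\Gamma$ satisfies $\mathfrak K(\Gamma)=\mathfrak K$.

By 4.2.1(1), exactly one flat closed subgroup $\Gamma\subset H\times H'$ lifts the graph of $f_0$ and has $\mathfrak K(\Gamma)=\mathfrak K$. By 4.2.1(2), it lies in $G\times G'$. The projection $\Gamma\to G$ is a map of flat $R$-schemes which is an isomorphism on special fibres. So it is an isomorphism, and $\Gamma$ is a graph. This proves Theorem 4.0.1. ∎

### 4.3. Complete regular local rings

Let $\mathcal R=\mathfrak S/E\mathfrak S$ be as in the Introduction, and let $\mathfrak n=(x_1,\dots,x_r)\subset\mathfrak S$. A *flat commutative formal group scheme of finite type* over $\mathcal R$ is a compatible system of $\mathcal R/\mathfrak m^a$-groups $G_a$, for $a\ge1$.

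A *complete Breuil module* is an $\mathfrak n$-adically complete $\mathfrak S$-module $\mathfrak M$, with $F$ and $V$ as before, such that the natural map
$$(\mathfrak M/\mathfrak n\mathfrak M)[x_1,\dots,x_r]\to\operatorname{gr}_{\mathfrak n}\mathfrak M$$
is bijective. Triples over $\mathfrak S$ are defined using these modules.

**4.3.1. Theorem.** *The special fibre and the module $\varprojlim\mathfrak M(G_a)$ give an equivalence from flat commutative formal group schemes of finite type over $\mathcal R$ to triples over $\mathfrak S$.*

*Proof.* Put $A_a=\mathfrak S/\mathfrak n^a$. By 4.0.1, it suffices to identify complete Breuil modules with compatible systems of Breuil modules over the $A_a$.

Since $\mathfrak n$ is finitely generated, complete $\mathfrak S$-modules are the same as compatible systems of $A_a$-modules. This identification commutes with $\sigma^*$, because $\sigma:\mathfrak S\to\mathfrak S$ is finite free and $\sigma(\mathfrak n)\mathfrak S$ contains a power of $\mathfrak n$.

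The modules $\mathfrak n^i/\mathfrak n^{i+1}$ are free over $W$. So the proof of the local flatness criterion shows that an $A_a$-module $P$ is relatively flat if and only if $\operatorname{gr}A_a\otimes_WP/\mathfrak nP\to\operatorname{gr}P$ is bijective. ∎

## 5. Dieudonné theory for unipotent groups

### 5.1. Comparison with the classical functor

For a unipotent $k$-group $G$, put $D(G)=\varinjlim_n\operatorname{Hom}(G,W_n)$, where $a\in W$ acts on $W_n$ through $\sigma^{1-n}(a)$. The functor $D$ is an exact anti-equivalence onto the finitely generated Dieudonné modules killed by a power of $V$ [DG70, V, §1, no. 4].

**5.1.1. Proposition.** *On unipotent $k$-groups, and on finite $k$-groups of $p$-power order, $M$ is isomorphic to the classical Dieudonné functor.*

*Proof.* For a prism $B$ over $(W,(p))$, the ghost map
$$W_n(B/pB)\to B/p^nB,\qquad(b_0,\dots,b_{n-1})\mapsto\sum_ip^i\,\tilde b_i^{\,p^{n-1-i}}$$
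is a well-defined ring homomorphism. It commutes with Frobenius and equals $\sigma^{n-1}$ on $W_n(k)$. Pulling back the extension $\mathcal O\xrightarrow{p^n}\mathcal O\to\mathcal O/p^n$ along it gives classes $\kappa_n\in M(W_n)$. They are compatible with the transition maps, and $\kappa_1=\kappa$.

Thus $f\mapsto f^*\kappa_n$ is a natural $W[\varphi]$-linear map $D(G)\to M(G)$. It is bijective for $\mathbb G_a$ by 2.1.2. By exactness it is bijective for smooth connected unipotent groups. For these it commutes with $V$, since $F$ is injective. Every unipotent $k$-group embeds in a power of some $W_n$, so it has a resolution by such groups. This settles the unipotent case.

A finite group of $p$-power order is canonically the product of a unipotent group and a group of multiplicative type. Let $G$ be of the second kind. Choose a finite Galois extension $k'$ that splits it, and let $X$ be its character group. Exactness gives $M(G_{k'})=X\otimes M(\mathbb G_{m,k'})$. By (P1), the functor $M$ commutes with the extension $k'/k$. By 2.1.3, $M(G)$ is therefore the module of Galois invariants of $X\otimes W(k')$, with $\varphi=p\otimes\sigma$ and $V=1\otimes\sigma^{-1}$. This is the classical module. ∎

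### 5.2. Matrices and characters

**5.2.1. Theorem.** *The three statements of Theorem B hold for every frame.*

*Proof.* (1) Combine 4.0.1 and 5.1.1.

(2) For a Honda matrix $u$ of size $d$, put $\mathfrak M_u=A[\varphi]^d/A[\varphi]^du$. Modulo $\mathfrak n$, the matrix $u$ is triangular with diagonal entries $p$. By 1.2.2, the module $\mathfrak M_u$ is relatively flat, and its reduction is an iterated extension of $d$ copies of $k[\varphi]$. So $F$ is injective modulo $\mathfrak n$, hence injective.

The cokernel of $F$ is $R^d$, since $u$ has constant term $E\cdot1_d$. Thus $\mathfrak M_u$ is a smooth Breuil module, and its reduction is the module of an iterated extension of $d$ copies of $\mathbb G_a$. Morphisms between such Breuil modules are the $A[\varphi]$-linear maps, by 1.2.3.

Conversely, let $G$ be smooth with connected unipotent special fibre. Then $M(G_0)$ has a filtration with quotients $M(\mathbb G_a)$. Choose $e_1,\dots,e_d\in\mathfrak M(G)$ lifting the generators $\kappa$ of the successive quotients. They generate $\mathfrak M(G)$ over $A[\varphi]$.

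Modulo $\mathfrak n$, the element $Ve_i$ lies in the Frobenius twist of the submodule generated by $e_1,\dots,e_{i-1}$. We can therefore express $Ve_i$ as an $A$-linear combination of the elements $1\otimes\varphi^le_j$, with coefficients in $\mathfrak n$ whenever $j\ge i$. Applying $F$ gives $d$ relations, which are the rows of a Honda matrix $u$. The resulting map $\mathfrak M_u\to\mathfrak M(G)$ is bijective modulo $\mathfrak n$, hence bijective.

(3) The module $A$ with $F=E$ and $V=1$ lifts $M(\mathbb G_m)$, by 2.1.3. By 4.0.1 and the rigidity of tori, it is $\mathfrak M(\mathbb G_m)$. A morphism from it to $\mathfrak M(G)$ is an element $m$ with $Vm=1\otimes m$.

Every such element reduces to zero, because $V$ is nilpotent on $M(G_0)$. Also $\operatorname{Hom}(G_0,\mathbb G_m)=0$. So these elements are exactly the morphisms of triples $\Phi(G)\to\Phi(\mathbb G_m)$. ∎

**5.2.2. Example.** The commutative deformations of $\mathbb G_a$ over $R$ are given by the polynomials $u=E+c_1\varphi+\dots+c_h\varphi^h$ with $c_i\in\mathfrak n$. Since $E\kappa=0$, the group $\mathbb G_{a,R}$ itself corresponds to $u=E$:
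$$\mathfrak M(\mathbb G_a)=\bigoplus_{i\ge0}\big(A/\sigma^i(E)\big)\,\varphi^i\kappa .$$
Its characters correspond to the finitely supported sequences $m_i\in A/\sigma^i(E)$ with $Em_i=\sigma(m_{i-1})$ for all $i\ge1$.

## Appendix A. Extensions by $\mathbb G_a$ and by differential forms

Let $G$ be a smooth connected $k$-group. The first lemma follows from Breen's computations [Br69, Br78]. We include a short proof valid for all $p$.

**A.1. Lemma.** *The group $\operatorname{Ext}^2(G,\mathbb G_a)$ of fppf abelian sheaves is zero.*

*Proof.* By the Breen–Deligne resolution, this group commutes with extension of $k$. By dévissage we may thus assume that $k$ is algebraically closed and that $G$ is $\mathbb G_m$, an abelian variety, or $\mathbb G_a$.

A class is represented by a strictly commutative Picard stack $\mathcal P$ with $\pi_0=G$ and $\pi_1=\mathbb G_a$ [SGA4, XVIII, 1.4]. Forgetting the commutativity constraint gives a group stack, classified by an element of $H^3(BG,\mathcal O_{BG})$. This element is primitive, because $\operatorname{Ext}^2(-,\mathbb G_a)$ is an additive functor. We check that it is zero.

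- For $\mathbb G_m$, the higher cohomology of $BG$ vanishes.
- For an abelian variety, $H^*(G,\mathcal O_G)$ is an exterior algebra. The bar spectral sequence shows that the cohomology of $BG$ lies in even degrees.
- For $\mathbb G_a$, see [Ja03, I, 4.27]. If $p$ is odd, the cohomology is free graded commutative on primitive generators of degrees $1$ and $2$. If $p=2$, it is polynomial on primitive generators of degree $1$. In both cases no nonzero primitive element has degree $3$.

So $\mathcal P\simeq G\times B\mathbb G_a$ as a group stack. Its commutativity constraint is then a biadditive map $c:G\times G\to\mathbb G_a$ with $c(x,x)=0$. This map is zero unless $G=\mathbb G_a$. In that case
$$c(x,y)=\sum_{i<j}c_{ij}\big(x^{p^i}y^{p^j}-x^{p^j}y^{p^i}\big)=b(x,y)-b(y,x)$$
with $b$ biadditive. Twisting the monoidal structure of the section $G\to\mathcal P$ by $\pm b$ makes it compatible with commutativity. Hence the class of $\mathcal P$ is zero. ∎

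**A.2. Lemma.** *On the étale site of smooth $k$-schemes, we have*
$$\operatorname{Hom}(G,\Omega^1)=\omega_G,\qquad\operatorname{Hom}(G,\Omega^2)=0,\qquad\operatorname{Ext}^1(G,\Omega^1)=0.$$

*Proof.* We trivialize $\Omega^1_{G^n}$ by invariant forms. A homomorphism $G\to\Omega^j$ is a primitive form, which we view as a function $\alpha:G\to\Lambda^j\omega_G$. For $j=1$, primitivity says that $\alpha$ is constant. For $j=2$, it forces the mixed component of the pullback under addition to vanish. That component is the image of $\alpha(x+y)$ under the injection $\Lambda^2\omega_G\to\omega_G\otimes\omega_G$, so $\alpha=0$.

An extension of $G$ by $\Omega^1$ has a primitive class $\tau\in H^1(G,\Omega^1_G)$. Restrict the sheaf $\Omega^1_{G\times G}$ to $G\times0$ and project to its second summand. This sends the pullback of $\tau$ under addition to $\tau$. It sends the pullbacks under both projections to zero. Hence $\tau=0$.

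The extension is therefore given by a symmetric cocycle $c\in\Omega^1(G\times G)$. Let $a,b:G\times G\to\omega_G$ be its two components. Symmetry gives $a(x,y)=b(y,x)$. The third component of the cocycle identity is
$$b(x+y,z)=b(y,z)+b(x,y+z).$$
Put $z=0$ and $\gamma(x)=b(x,0)$. We obtain $b(x,y)=\gamma(x+y)-\gamma(y)$, and then $a(x,y)=\gamma(x+y)-\gamma(x)$. Thus $c$ is the coboundary of the $1$-form $\gamma$. ∎
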